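\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{palatino}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\numberwithin{theorem}{section}

\newcommand{\dfn}[1]{{\em #1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator\tb{tb}
\DeclareMathOperator\tbb{\overline{\tb}}
\DeclareMathOperator\br{br}
\DeclareMathOperator\eu{eu}

\begin{document}

\title[Widths, satellites and non-thickenable tori]{Widths, satellites and non-thickenable tori of alternating knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the contact width of every non-trivial alternating, positive or $+$adequate knot equals its maximal Thurston-Bennequin invariant. We then prove that widths bound the arc index of satellites. As a result, a satellite with wrapping number $\omega$ of an alternating knot with crossing number $c>0$ has at least $\omega(c+2)-2$ crossings. This settles the satellite crossing number problem for alternating companions and arbitrary patterns. Finally, we find all the non-integral slopes of non-thickenable tori for two-bridge knots.
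\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The Legendrian cables and satellites of a knot $K$ are governed by the solid tori in $(S^3,\xi_{std})$ with core $K$ \cite{CEM24, EH05, ELT12, EV18}. Such a solid torus, with convex boundary, has \dfn{slope} $q/p$ if its dividing curves run $p$ times along the Seifert longitude and $q$ times along the meridian. Etnyre and Honda \cite{EH05} defined the \dfn{width} $w(K)$ as the supremum of these slopes. It satisfies
\[
\tbb(K)\leq w(K)\leq \tbb(K)+1.
\]
They called $K$ \dfn{uniformly thick} if each of its solid tori lies in a standard neighborhood of a Legendrian representative with maximal $\tb$. At the other extreme, a solid torus is \dfn{non-thickenable} if all concentric solid tori containing it have the same slope as it does.

Etnyre, Li and Tosun \cite[Conjecture~1.5]{ELT25} conjectured that $w(K)=\tbb(K)$ whenever $K$ is not Lagrangian slice. The equality has been verified for torus knots, twist knots, many cables, and $L$-space knots with $\tbb=2g-1$ \cite{CEMR25, EH05, ELT12, ELT25, GM20}. Our first result proves it under a condition that can be read from a single front. A normal ruling of a front determines a surface, with a disk for each eye and a band for each switch (see Section~\ref{sec:rulings}).

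\begin{theorem}\label{width}
If a front of the knot $K$ has a normal ruling whose surface is not a disk, then
\[
w(K)=\tbb(K).
\]
\end{theorem}

The ruling need not be graded or orientable. Disks must be excluded, since the unknot has $\tbb=-1$ and width $0$.

\begin{corollary}\label{adequate}
Every non-trivial $+$adequate knot satisfies $w(K)=\tbb(K)$. In particular this holds for all non-trivial alternating knots and all non-trivial positive knots.
\end{corollary}

\begin{proof}
K\'alm\'an \cite{Kalman08}, extending work of Tanaka on positive links and of Ng on alternating links, showed that a $+$adequate diagram can be redrawn as a front with a normal ruling that switches at every crossing. The surface of this ruling is the state surface of the diagram. It is embedded in $S^3$ with boundary $K$, so it is not a disk.
\end{proof}

We next apply widths to satellites. A \dfn{pattern} is a knot $P$ in $S^1\times D^2$. Its \dfn{wrapping number} $\omega(P)$ is the least number of points in which it meets a meridian disk, and $P(K)$ denotes the satellite with companion $K$. The following statement was known for uniformly thick companions by work of Etnyre and V\'ertesi \cite{EV18}. It turns out that only the width matters.

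\begin{theorem}\label{sattb}
Suppose $w(K)=\tbb(K)$, and let $L$ be any Legendrian representative of $K$ with maximal $\tb$. Then for every pattern $P$, the number $\tbb(P(K))$ is attained inside a standard neighborhood of $L$. In particular it depends only on $P$ and $\tbb(K)$.
\end{theorem}

So one may exchange a companion for a more convenient one. Exchanging it for a torus knot leads to a lower bound on the arc index $\alpha$, which is the least size of a grid diagram. We write $\overline K$ for the mirror of $K$.

\begin{theorem}\label{arc}
Suppose that each of $K$ and $\overline K$ either is not Lagrangian slice or has width equal to its maximal Thurston-Bennequin invariant. Then for every pattern $P$,
\[
\alpha(P(K))\geq \omega(P)\,\bigl(-w(K)-w(\overline K)\bigr)\geq \omega(P)\,(\alpha(K)-2).
\]
If $w(K)=\tbb(K)$ and $w(\overline K)=\tbb(\overline K)$, then $\alpha(P(K))\geq \omega(P)\,\alpha(K)$.
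\end{theorem}

The last inequality is an equality for the $(p,q)$-cables with $\tbb(K)<q/p<-\tbb(\overline K)$. For earlier work on the arc index of cables and Whitehead doubles see \cite{LT16}.

Problem~1.67 in Kirby's list \cite{Kirby97} asks whether the crossing number $c$ of a satellite must exceed that of its companion. Lackenby \cite{Lackenby14} proved that it is at least $10^{-13}c(K)$. For adequate companions and special patterns, such as cables, Whitehead doubles and adequate patterns, there are strong bounds from Jones polynomials \cite{JP17, KL23, KM24}. Our results answer the question for alternating companions, with no condition on the pattern.

\begin{corollary}\label{crossing}
Let $K$ be a non-trivial alternating knot and $P$ any pattern. Then
\[
c(P(K))\geq \omega(P)\,(c(K)+2)-2.
\]
In particular $c(P(K))\geq c(K)$ if $\omega(P)=1$, and $c(P(K))\geq 2c(K)+2$ if $\omega(P)\geq 2$.
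\end{corollary}

\begin{proof}
Every knot satisfies $\alpha\leq c+2$ \cite{BP00}, with equality for alternating knots \cite{BP00, MB98}. Corollary~\ref{adequate} applies to both $K$ and $\overline K$, so the last part of Theorem~\ref{arc} gives the result.
\end{proof}

A knot with $w=\tbb$ can still fail to be uniformly thick because it has non-thickenable tori. Those constructed in \cite{EH05, ELT12, ELT25} belong to fibered knots, and \cite[Question~1.12]{ELT25} asks what happens for non-fibered knots. For non-integral slopes we give the full answer for two-bridge knots.

\begin{theorem}\label{twobridge}
Let $K$ be a two-bridge knot of genus $g$.
\begin{enumerate}
\item If $K$ is not a positive knot, then it has no non-thickenable torus of non-integral slope.
\item If $K$ is a positive knot, then a non-integer is the slope of a non-thickenable torus if and only if it equals $(2g-1)/b$ for a positive integer $b$.
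\end{enumerate}
\end{theorem}

The only fibered positive two-bridge knots are torus knots, so Item~(2) gives infinitely many non-fibered hyperbolic knots with non-thickenable tori in $\xi_{std}$. They include the twist knots called $K_n$ in \cite{CEMR25}, for even $n\leq-4$. Contrary to the statement of \cite[Theorem~1.5]{CEMR25}, these twist knots are therefore not uniformly thick. The proof of Item~(1) also settles the case of the figure eight knot, which is left open in that paper.

\begin{corollary}\label{eight}
If $K$ is a two-bridge knot that is not positive, then each of its solid tori with two dividing curves lies in a standard neighborhood of a Legendrian representative of $K$. The figure eight knot is uniformly thick.
\end{corollary}

We do not classify non-thickenable tori of integral slope. We also leave the following two questions open.

\begin{question}
Is $\alpha(P(K))\geq\alpha(K)$ when $K$ is Lagrangian slice and $\omega(P)\geq 2$?
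\end{question}

\begin{question}
Does Item~(2) of Theorem~\ref{twobridge} hold for all non-trivial positive knots?
\end{question}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Background}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
We assume familiarity with convex surfaces and the Farey graph, as in \cite{Honda00a}. Here we state the results from the literature that our proofs use. For a convex surface with positive and negative regions $R_\pm$ we write $\eu=\chi(R_+)-\chi(R_-)$.

%------------------------------------------------------------------------
\subsection{Tight solid tori}\label{sec:tori}
%------------------------------------------------------------------------
Let $N_n$ be the standard neighborhood of a Legendrian knot with $\tb=n$. For $t\in\R$ let $V_t$ be $S^1\times D^2$ with the rotationally symmetric contact structure in which the core is transverse and the concentric tori have linear characteristic foliations, with slopes increasing from $-\infty$ to $t$. The $m$-fold cyclic cover of $V_t$ is $V_{mt}$. Apart from the $V_t$, our contact solid tori have convex boundary, and their meridian disks are convex and bounded by ruling curves.

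When we say that one solid torus \dfn{embeds} in another, we mean by a contact embedding that is smoothly isotopic to the identity of $S^1\times D^2$. It need not preserve co-orientations.

Let $S$ be a tight solid torus with $2k$ dividing curves of slope $t$, and let $b_0$ be the denominator of $t$. The following facts are part of the classification of Giroux and Honda \cite{Giroux00, Honda00a}.
\begin{enumerate}
\item[(S1)] $S$ is obtained from a solid torus $S_0\subset S$ with two dividing curves of slope $t$ by folding the boundary $k-1$ times. A fold can be made inside an invariant neighborhood of the boundary, so $S$ embeds in $S_0$. Each fold changes $\eu$ of a meridian disk by $\pm b_0$.
\item[(S2)] If $t$ is an integer then $S_0=N_t$. Otherwise $S_0$ is a union of $N_{\lfloor t\rfloor}$ and basic slices. It is universally tight exactly when all these slices have the same sign. This sign does not depend on the decomposition, and it determines the sign in $\eu=\pm(b_0-1)$ for a meridian disk of $S_0$.
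\item[(S3)] If $S_0$ is universally tight then it embeds in $V_{t'}$ for all $t'>t$. Also $V_{t'}$ embeds in $N_n$ for all $t'<n$.
\item[(S4)] Every rational number less than $t$ is the slope of a concentric solid torus in $S$.
\end{enumerate}

\begin{theorem}[Etnyre-Li-Tosun {\cite[Theorem~1.9]{ELT25}}]\label{ut}
A solid torus in $(S^3,\xi_{std})$ with two dividing curves can fail to be universally tight only if its core is Lagrangian slice and its slope lies in $(-1/2,0)$.
\end{theorem}

A Lagrangian slice knot has $\tbb=-1$. So the exception in this theorem never occurs for a knot with $w=\tbb$.

%------------------------------------------------------------------------
\subsection{Normal rulings}\label{sec:rulings}
%------------------------------------------------------------------------
A \dfn{ruling} decomposes a front into \dfn{eyes}. An eye is a pair of paths, monotone in $x$, that run from a left cusp to a right cusp and meet only at their ends. A crossing at which the two paths turn, instead of going straight, is a \dfn{switch}. On a generic vertical line the eyes pair up the strands. The ruling is \dfn{normal} if near each switch the two pairs involved are nested or disjoint, and not interlaced. The \dfn{surface} of the ruling has a disk for each eye and a half-twisted band for each switch. Its boundary is identified with the knot.

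\begin{theorem}[Rutherford \cite{Rutherford06}]\label{ruth}
A Legendrian knot whose front has a normal ruling maximizes $\tb$ in its knot type.
\end{theorem}

%------------------------------------------------------------------------
\subsection{Arc index and bridge number}
%------------------------------------------------------------------------
For an oriented Legendrian link, $\tb$ is the total linking number with its contact push-off.

\begin{theorem}[Dynnikov-Prasolov \cite{DP13}]\label{dp}
Every oriented link $J$ satisfies $\tbb(J)+\tbb(\overline J)=-\alpha(J)$.
\end{theorem}

Let $\br$ denote the bridge number. A grid diagram of size $n$ has $n$ corners at the tops of its vertical segments. These are the maxima of the two diagonal height functions, so
\begin{equation}\label{bridge}
\alpha(J)\geq 2\br(J).
\end{equation}

\begin{theorem}[Schubert \cite{Schubert54}]\label{schubert}
If a link $J$ has wrapping number $\omega$ in a solid torus whose core is a non-trivial knot $T$, then $\br(J)\geq\omega\br(T)$. The $(p,p+1)$-torus knot has bridge number $p$.
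\end{theorem}

The inequality is often stated for knots $J$. The proof in \cite{Schultens03} does not use that $J$ is connected; see also \cite{TT25}.

%------------------------------------------------------------------------
\subsection{Bypasses}\label{sec:bypass}
%------------------------------------------------------------------------
A bypass is attached along an arc $c$ that meets three strands $\gamma_1,\gamma_2,\gamma_3$ of the dividing set in turn, cutting each into two halves. The attachment joins the halves of $\gamma_1$ and $\gamma_2$ on one side of $c$, joins the halves of $\gamma_2$ and $\gamma_3$ on the other side, and joins the remaining two halves along $c$. The orientation of the surface determines which side is which.

We use the following facts from \cite{Honda00a, Honda02}. A contact structure on $\Sigma\times[0,1]$ that has convex ends and is invariant near $\partial\Sigma\times[0,1]$ is a sequence of bypass attachments. Bypasses with disjoint attaching arcs can be attached in either order. If a half of $c$ cuts off a half-disk from the complement of the dividing set, and this half-disk misses the far end of $c$, then the bypass is trivial or creates a closed dividing curve. Trivial bypasses can be discarded. On a sphere, a bypass that takes a connected dividing set to a connected one is trivial. Finally, on a convex surface with Legendrian boundary, other than a disk with one dividing arc, a boundary parallel dividing arc yields a bypass along the boundary.

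%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Widths from rulings}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
In this section we prove Theorem~\ref{width} by finding normal rulings on cables whose slopes decrease to $\tbb(K)$. The rulings come from linear algebra. The objects below are an ungraded form of the sheaves of Shende, Treumann and Zaslow \cite{STZ17}. The idea that higher rank objects on a knot give rulings of its satellites is due to Ng and Rutherford \cite{NR13}; see also \cite{LR20}.

A \dfn{rank $m$ system} on a front assigns the following data to each vertical line that misses the cusps and crossings:
\begin{itemize}
\item a complex vector space $U$ with a filtration $0=U_0\subset U_1\subset\cdots\subset U_k=U$, having one step for each strand (numbered from the bottom), with $\dim U_i/U_{i-1}=m$;
\item a linear map $d\colon U\to U$ with $d(U_i)\subset U_{i-1}$ and $\ker d=\operatorname{im} d$.
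\end{itemize}
The data are locally constant. At crossings and cusps they change as follows, up to a chosen isomorphism.
\begin{itemize}
\item At a crossing of strands $i$ and $i+1$, only $U_i$ changes. It is replaced by a subspace $U_i'$ with $U_{i+1}/U_{i-1}=U_i/U_{i-1}\oplus U_i'/U_{i-1}$.
\item At a cusp one adds or removes a direct summand supported on the two strands of the cusp, on which $d$ is an isomorphism from the upper strand to the lower one.
\end{itemize}
The quotients $U_i/U_{i-1}$ form a local system on the knot. At a cusp we identify them using $d$. At a crossing we use the isomorphisms $U_i/U_{i-1}\to U_{i+1}/U_i'$ and $U_i'/U_{i-1}\to U_{i+1}/U_i$. We call the holonomy of this local system the \dfn{monodromy}.

A pairing of the strands on a vertical line determines \dfn{standard data}. These have a copy of $W=\C^m$ for each strand, and $d$ is the identity from the upper member of each pair to the lower member. Suppose strands $i$ and $i+1$ lie in different pairs, and let $h\in GL(W)$. We will use the following observation twice.
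\begin{enumerate}
\item[$(*)$] If the two pairs are nested or disjoint, there is a map $\phi$ commuting with $d$ that equals $h$ from strand $i$ to strand $i+1$, and whose only other component, if any, strictly lowers the filtration. If the pairs are interlaced, the same is true with $h$ going from strand $i+1$ to strand $i$.
\end{enumerate}
Indeed, if both strands are upper members of their pairs, or both are lower members, the second component is $h$ between their partners. Otherwise $h$ goes from an upper member to a lower member, and it already commutes with $d$. In all cases $\phi^2=0$, so $1+\phi$ is an automorphism of $(U,d)$.

The next lemma goes back to Chekanov and Pushkar' \cite{CP05}.

\begin{lemma}\label{rankone}
A front with a rank $1$ system has a normal ruling.
\end{lemma}

\begin{proof}
By Barannikov's normal form \cite{Barannikov94}, the data on each vertical line are isomorphic to the standard data of a unique pairing. Let $e_1,\ldots,e_k$ be the resulting basis. The two strands at a cusp are paired. The two strands at a crossing are not, because $d$ vanishes on $U_{i+1}/U_{i-1}$.

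At a crossing, $U_i'$ is spanned modulo $U_{i-1}$ by a vector $e_{i+1}+ae_i$. If $a=0$, the pairing follows the strands straight through the crossing. Suppose $a\neq0$. If the pairs are interlaced, $(*)$ gives an automorphism of the old data that reduces us to the case $a=0$. If they are nested or disjoint, $(*)$ with $h=a^{-1}$ gives an automorphism of $(U,d)$ taking the old filtration to the new one. Then the pairing of positions is unchanged, and the crossing is a normal switch.
\end{proof}

\begin{lemma}\label{monodromy}
If a front of a knot $L$ has a normal ruling whose surface $F$ is not a disk, then for every $m$ it has a rank $m$ system whose monodromy has $m$ distinct eigenvalues.
\end{lemma}

\begin{proof}
On each vertical line take the standard data of the pairing given by the ruling. At cusps, and at crossings that are not switches, these fit together in the obvious way.

At a switch, let $D$ and $D'$ be the eyes containing strands $i$ and $i+1$. Choose any $h\in GL(W)$ and take $\phi$ from $(*)$. The map $1+\phi$ preserves $U_j$ for $j\neq i$. It takes $U_i$ to a subspace $U_i'$ which modulo $U_{i-1}$ is the graph of $h$. This graph is complementary to $U_i/U_{i-1}$ because $h$ is invertible. So the new filtration obeys the rule for a crossing, and $1+\phi$ identifies the new data with the standard data.

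With this identification, the local system is the identity along all strands other than the two that cross. Along either of those two, the transport from $D$ to $D'$ is $\pm h$. Label the band of $F$ at this switch by $h$. The labels define a representation $\pi_1(F)\to GL(W)$, and every representation arises in this way. Up to sign, the monodromy is the image of $\partial F$.

The surface $F$ has one boundary component and is not a disk. So $\partial F$ is a non-empty product of squares, or of commutators, of free generators of $\pi_1(F)$. A diagonal matrix of determinant $1$ is a square. It is also the commutator of a cyclic permutation matrix with a diagonal matrix. Hence $\partial F$ can be sent to any such matrix, and we choose one with distinct entries.
\end{proof}

Let $L_m$ be obtained from $m$ copies of the front of $L$, shifted slightly in the vertical direction, by inserting $m-1$ crossings that take an outermost copy across all the others. If $\tb(L)=n$, then $L_m$ is a Legendrian $(m,mn+1)$-cable and
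\begin{equation}\label{cabletb}
\tb(L_m)=m^2n+m-1.
\end{equation}

\begin{lemma}\label{cable}
If the front of $L$ has a rank $m$ system whose monodromy $M$ has distinct eigenvalues, then the front of $L_m$ has a rank $1$ system.
\end{lemma}

\begin{proof}
Work in the stalk at the point where the crossings are inserted. Choose a cyclic vector $v$ for $M$, and let $G_j=\langle v,Mv,\ldots,M^{j-1}v\rangle$. Transporting the complete flag $G$ once around $L$ brings it back as $MG$. For $j<m$ we have $MG_j\subset G_{j+1}$ and $MG_j\neq G_j$. So we can return from $MG$ to $G$ by replacing $MG_j$ with $G_j$ for $j=m-1,\ldots,1$ in turn. These replacements obey the rule for the $m-1$ inserted crossings. (If the crossings occur in the opposite order, define $G$ using $M^{-1}$.)

We now have a complete flag in each quotient $U_i/U_{i-1}$. These refine the filtration of $U$ to a complete flag, which $d$ strictly lowers. It remains to treat the crossings and cusps of $L$.

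At a crossing of $L$, write $U_{i+1}/U_{i-1}=A\oplus B$ with $A=U_i/U_{i-1}$ and $B=U'_i/U_{i-1}$. The map $d$ vanishes on this quotient, and $A$ and $B$ carry flags. The subspaces $A_j\oplus B_l$ give the flags needed at the corresponding $m^2$ crossings of $L_m$.

At a cusp of $L$, choose a basis adapted to the flag on the upper strand, and take its image under $d$ on the lower strand. This splits the summand into $m$ summands of rank $1$, one for each cusp of $L_m$. At the crossings of $L_m$ next to these cusps we simply reorder the basis vectors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{width}]
Let $L$ be the Legendrian knot with the given ruling and let $n=\tb(L)$. Then $n=\tbb(K)$ by Theorem~\ref{ruth}. By the three lemmas above, $L_m$ has a normal ruling for every $m\geq2$. So $L_m$ maximizes $\tb$ among Legendrian $(m,mn+1)$-cables of $K$.

Suppose $w(K)>n$. By (S4), for large $m$ there is a solid torus of slope $n+1/m$ in the knot type $K$. A Legendrian divide on its boundary is an $(m,mn+1)$-cable of $K$ whose contact framing is the framing given by the torus. Thus it has $\tb=m(mn+1)$. By \eqref{cabletb} this exceeds $\tb(L_m)$, a contradiction.
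\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Satellite knots}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
In this section we prove Theorems~\ref{sattb} and~\ref{arc}. A companion solid torus need not thicken inside $S^3$, but we will only need to thicken it abstractly.

For an oriented Legendrian link $\Lambda$ in a contact $S^1\times D^2$, define $\tb(\Lambda)$ using the standard smooth embedding of $S^1\times D^2$ in $S^3$. Suppose the solid torus is contact embedded in $S^3$, along any knot, so that its longitude has framing $f$. Then the image of $\Lambda$ has Thurston-Bennequin invariant
\begin{equation}\label{reframe}
\tb(\Lambda)+fu^2,
\end{equation}
where $u$ is the total winding number of $\Lambda$. Passing to the preimage of $\Lambda$ in the $m$-fold cyclic cover preserves $u$ and multiplies $\tb(\Lambda)$ by $m$. Both statements follow by counting crossings in a diagram on the annulus.

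\begin{proof}[Proof of Theorem~\ref{sattb}]
Let $n=\tbb(K)$, and let $\Lambda$ be a Legendrian representative of $P(K)$ with maximal $\tb$. It lies, as the pattern $P$, in a solid torus $S$ in the knot type $K$. We make $\partial S$ convex, and then its slope is at most $w(K)=n$. The solid torus $S_0$ in (S1) is universally tight by Theorem~\ref{ut}. So $S$ embeds in $N_n$ by (S1)--(S3). Identify $N_n$ with a standard neighborhood of $L$. The image of $\Lambda$ again represents $P(K)$, and it has the same $\tb$ by \eqref{reframe}.
\end{proof}

For Theorem~\ref{arc} we pass to cyclic covers, so we need to know that these do not lower the wrapping number.

\begin{lemma}\label{wrap}
The preimage of a pattern $P$ in a finite cyclic cover of $S^1\times D^2$ has wrapping number at least $\omega(P)$.
\end{lemma}

\begin{proof}
A meridian disk of a finite cover lifts to $\R\times D^2$, so it is enough to consider meridian disks there. Write $|X|$ for the number of points in which $X$ meets the preimage of $P$. Let $D\subset S^1\times D^2$ be a meridian disk realizing $\omega(P)$, and let $\widetilde D$ be its preimage. Choose a meridian disk $D'$ of $\R\times D^2$, transverse to $\widetilde D$ and with boundary disjoint from it, that minimizes first $|D'|$ and then the number of circles in $D'\cap\widetilde D$. If there are no circles, then $D'$ projects to an embedded meridian disk and we are done.

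Otherwise each circle $\gamma$ bounds disks $\delta(\gamma)\subset\widetilde D$ and $\delta'(\gamma)\subset D'$. If $\gamma$ is innermost on $D'$, exchanging these disks turns $D$ into another embedded meridian disk, so $|\delta(\gamma)|\leq|\delta'(\gamma)|$. If $\gamma$ is innermost on $\widetilde D$, exchanging them turns $D'$ into an embedded disk with fewer circles of intersection, so $|\delta'(\gamma)|<|\delta(\gamma)|$.

Among the circles innermost on $D'$, choose $\gamma_0$ with $|\delta'(\gamma_0)|$ least. Choose $\gamma_1\subset\delta(\gamma_0)$ innermost on $\widetilde D$, and then $\gamma_2\subset\delta'(\gamma_1)$ innermost on $D'$. We get the contradiction
\[
|\delta'(\gamma_2)|\leq|\delta'(\gamma_1)|<|\delta(\gamma_1)|\leq|\delta(\gamma_0)|\leq|\delta'(\gamma_0)|. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{arc}]
By Theorem~\ref{dp} and the bound $w\leq\tbb+1$, everything follows from the first inequality. To prove it we may assume $w(K)+w(\overline K)<0$. Choose $t_+>w(K)$ and $t_->w(\overline K)$ with $t_++t_-<0$.

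Let $\Lambda_+$ and $\Lambda_-$ be Legendrian representatives with maximal $\tb$ of $P(K)$ and of its mirror $\overline P(\overline K)$. Here $\overline P$ is the image of $P$ under a reflection of the $D^2$ factor. Theorem~\ref{dp} gives
\[
\tb(\Lambda_+)+\tb(\Lambda_-)=-\alpha(P(K)).
\]
Each $\Lambda_\pm$ lies in a companion solid torus with convex boundary. By our hypothesis, Theorem~\ref{ut}, (S1) and (S3), this solid torus embeds in $V_{t_\pm}$. Taking $m$-fold cyclic covers, we obtain Legendrian links $\widetilde\Lambda_\pm\subset V_{mt_\pm}$. They are smoothly the mirrors of one another, and $\tb(\widetilde\Lambda_\pm)=m\tb(\Lambda_\pm)$.

Let $n_\pm=\lfloor mt_\pm\rfloor+1$, and let $p$ be the largest integer with $2p+1\leq-n_+-n_-$. As $m\to\infty$ we have $2p/m\to-t_+-t_-$, so we may assume $p\geq2$. Let $T$ be the positive $(p,p+1)$-torus knot. By \cite{EH01},
\[
\tbb(T)=p^2-p-1,\qquad \tbb(\overline T)=-p^2-p.
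\]
Set $f=\tbb(T)-n_+$. Then
\[
mt_++f<\tbb(T),\qquad mt_--f<n_-+n_+-\tbb(T)\leq\tbb(\overline T).
\]
By (S3) we can therefore place $V_{mt_+}$ in $(S^3,\xi_{std})$ along $T$ with framing $f$, and $V_{mt_-}$ along $\overline T$ with framing $-f$. The images of $\widetilde\Lambda_+$ and $\widetilde\Lambda_-$ represent a link $J$ and its mirror $\overline J$. When we add their Thurston-Bennequin invariants, the correction terms in \eqref{reframe} cancel. Hence
\[
-m\,\alpha(P(K))\leq\tbb(J)+\tbb(\overline J)=-\alpha(J).
\]
On the other hand, \eqref{bridge}, Theorem~\ref{schubert} and Lemma~\ref{wrap} give
\[
\alpha(J)\geq2\br(J)\geq 2p\,\omega(P).
\]
Divide by $m$ and let $m\to\infty$. This gives $\alpha(P(K))\geq\omega(P)(-t_+-t_-)$. Now let $t_+$ and $t_-$ decrease to the two widths.
\end{proof}

We check the claim about equality made in the introduction. For $\tbb(K)<q/p<-\tbb(\overline K)$, inserting positive braids into $p$-copies gives Legendrian representatives of the $(p,q)$-cable and of its mirror with invariants $pq-q+p\tbb(K)$ and $-pq+q+p\tbb(\overline K)$. Their sum is $-p\,\alpha(K)$, so by Theorem~\ref{dp} the cable has arc index at most $p\,\alpha(K)$.

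%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Non-thickenable tori for two-bridge knots}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
In this section we prove Theorem~\ref{twobridge} by following a convex bridge sphere from the lower bridges to the upper ones. Convex four-holed spheres were used to study twist knots in \cite{ENV13, GM20}, and the paths in the Farey graph that we find are those of Hatcher and Thurston \cite{HT85}.

Throughout, $K$ is a two-bridge knot and $S$ is a solid torus in its knot type whose ruling curves are meridians. We write $E$ for the exterior of $S$, and $2b$ for the number of points in which a meridian meets the dividing set. Two-bridge knots are alternating. So by Corollary~\ref{adequate} and Theorem~\ref{ut}, all solid tori for $K$ with two dividing curves are universally tight.

Suppose $b\geq2$. Attaching a bypass in $E$ along a ruling curve then lowers $b$. It removes two dividing curves if there are more than two, and otherwise it replaces the slope by a Farey neighbor with smaller denominator. We call $S$ \dfn{rigid} if $b\geq2$ and there is no such bypass.

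%------------------------------------------------------------------------
\subsection{Paths in the Farey graph}
%------------------------------------------------------------------------
A bridge sphere meets $E$ in a four-holed sphere $\Sigma$. Each vertex $s$ of the Farey graph corresponds to a pair of disjoint arcs in $\Sigma$ joining the four holes in pairs. Two vertices are adjacent when the four arcs form a quadrilateral, and the three vertices of a triangle give the six edges of a tetrahedron. Let $s_-$ and $s_+$ be the vertices given by the lower and upper bridges. We call a vertex \dfn{orientable} if each of its arcs joins holes through which $K$ passes in opposite directions. Every triangle has exactly two orientable vertices.

A path $s_-=s_0,s_1,\ldots,s_{k+1}=s_+$ determines a spanning surface $F$ for $K$ \cite{HT85}. It meets successive copies of $\Sigma$ in the arcs $s_i$, has a saddle for each edge, and is capped by two disks at each end. It is a linear plumbing of $k$ bands. The $i$th band has $c_i$ half twists, where $c_i$ is the signed number of triangles through which the path turns at $s_i$. We write $\sigma$ for the boundary slope of $F$, which is an integer.

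There is a unique path with all vertices orientable and all $c_i\neq0$. We call it the \dfn{Seifert path}. Its $c_i$ are even and its surface is a minimal genus Seifert surface, so $k=2g$ and $\sigma=0$. The knot $K$ is positive if and only if all the bands of this surface twist in the same sense as a positive Hopf band. (In that case the plumbing diagram is positive. Conversely, a positive alternating knot has a positive alternating diagram \cite{Nakamura00}, so its symmetrized Seifert form is definite.)

%------------------------------------------------------------------------
\subsection{The exterior of a rigid solid torus}
%------------------------------------------------------------------------
All convex copies of $\Sigma$ below are bounded by ruling curves. We write $ws$ for $w$ parallel copies of each arc of $s$, and call $w$ the \dfn{weight} of $s$.

\begin{lemma}\label{states}
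If $S$ is rigid, then the dividing set of any convex copy of $\Sigma$ has the form $ws+w's'+w''s''$, where $s,s',s''$ span a triangle, $w+w'+w''=2b$, and at least two weights are non-zero.
\end{lemma}

\begin{proof}
Capping $\Sigma$ with meridian disks gives a convex sphere, whose dividing set is connected. So $\Sigma$ has no closed dividing curves. It has no boundary parallel arcs since $S$ is rigid.

Each hole carries $2b$ endpoints. An arc from a hole $A$ to itself would cut off one other hole $B$. All $2b$ arcs from $B$ would then end on $A$, which gives $A$ too many endpoints. Two non-parallel arcs from $A$ to $B$ would separate the other two holes. All $4b$ arcs from those holes would then end on $A$ or $B$, which is again too many. So the parallel classes of arcs lie along the edges of a tetrahedron. As all holes have the same number of endpoints, opposite edges carry the same number of arcs. If only one weight were non-zero, the dividing set of the sphere would be disconnected.
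\end{proof}

The complementary regions of such a dividing set are strips, together with four triangles or two quadrilaterals. Here we count only the sides that are dividing arcs.

\begin{lemma}\label{moves}
There is a cyclic order on the vertices of the Farey graph, depending only on the orientation of $\Sigma$, with the following property. If $S$ is rigid, then every non-trivial bypass attached to the front of $\Sigma$ in $E$ has one of these effects, where $(s,s',e)$ is a positively ordered triangle:
\begin{enumerate}
\item $ws+w's'+e$ becomes $(w-1)s+(w'+1)s'+e$, where $w\geq1$ and $w'\geq0$;
\item $(2b-1)s+e$ becomes $(2b-1)s+s'$;
\item the change in (2), made twice in succession.
\end{enumerate}
\end{lemma}

In case (1) we say that the bypass \dfn{pivots} on $e$.

\begin{proof}
We use the notation of Section~\ref{sec:bypass}. Lemma~\ref{states} applies both before and after the attachment. All regions are disks, so each half of $c$ joins two different sides of a region; otherwise the bypass is trivial or creates a closed curve. Neither half lies in a strip, since that would create a boundary parallel arc. So $\gamma_2$ belongs to a vertex $e$ of weight $1$.

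Name the holes so that $\gamma_2=AC$, with $\gamma_1$ joined to the half of $\gamma_2$ at $C$ and $\gamma_3$ joined to the half at $A$. To avoid a boundary parallel arc, $\gamma_1$ must not end at $C$ and $\gamma_3$ must not end at $A$.

If the regions next to $\gamma_2$ are triangles $ABC$ and $ACD$, this forces $\gamma_1=AB$ and $\gamma_3=CD$. These two arcs form a vertex $s$. The attachment replaces them by $BC$ and $AD$, which form a vertex $s'$, and it replaces $\gamma_2$ by a new copy of $AC$. This is (1). The rule that gives $s'$ from $s$ and $e$ uses only the orientation of $\Sigma$. So all the triples $(s,s',e)$ that arise have the same cyclic order, and we declare it positive.

If the regions are quadrilaterals, their sides are $AB$ and $CD$, of weight $2b-1$, and $AC$ and $BD$, of weight $1$. Now $\gamma_1$ is $AB$ or $BD$, and $\gamma_3$ is $CD$ or $BD$.
\begin{itemize}
\item The choice $(AB,CD)$ gives (1) as before, with $w'=0$.
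\item The choice $(AB,BD)$ replaces $AB$, $AC$ and $BD$ by a new copy of $AB$ and the same arcs $BC$ and $AD$ as in the previous case. This is (2). The choice $(BD,CD)$ is symmetric.
\item For $(BD,BD)$ the result depends on the order of the two ends of $c$ along $BD$. One order creates a closed curve. The other applies a full twist about the curve separating $AB$ from $CD$, in the same sense as the half twist in (2). This is (3).\qedhere
\end{itemize}
\end{proof}

Let $(s,s',e)$ be a positively ordered triangle. A \dfn{transfer} is a sequence of $2b-1$ pivots on $e$, taking $(2b-1)s+e$ to $(2b-1)s'+e$. A \dfn{rotation} is a bypass of type (2) or (3), or a pivot on $e$ followed by a pivot on $s'$ that together have the effect in (2). Since $2b-1\geq3$, a rotation leaves at least one copy of each arc of $s$ untouched.

An \dfn{end piece} of $E$ is built as follows. Take two disjoint annuli in $\partial S$ bounded by ruling curves, one around each lower bridge, and take invariant collars of them in $E$. Join the collars by a contact $1$-handle whose core is a Legendrian realization of the lower tunnel, with ends on the dividing set. The frontier of each collar has $2b$ parallel dividing arcs, and the handle reconnects one arc from each. So the frontier of the end piece is a copy of $\Sigma$ with dividing set $(2b-1)s_-+e$, for some neighbor $e$ of $s_-$. There is a similar end piece at the upper bridges, and the rest of $E$ is $\Sigma\times[0,1]$.

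\begin{proposition}\label{structure}
If $S$ is rigid, then $E$ consists of two end pieces joined by a sequence of transfers and rotations.
\end{proposition}

\begin{proof}
Decompose $\Sigma\times[0,1]$ into non-trivial bypasses. Consider a level with dividing set $(2b-1)s+e$. If the next bypass is not a rotation, it pivots on $e$ and gives $(2b-2)s+s'+e$. The bypass after that either pivots on $s'$, completing a rotation, or pivots on $e$. In the second case Lemma~\ref{moves} allows only pivots on $e$ until we reach $s+(2b-2)s'+e$. One more pivot on $e$ completes a transfer. So we need only rule out a pivot on $s$ at this level.

Suppose there is one, with attaching arc $c'$. Let $c$ be the attaching arc of the preceding pivot, with $\gamma_1=AB$, $\gamma_2=AC$ and $\gamma_3=CD$. Before that pivot $s$ had weight $2$ and $s'$ had weight $2b-3\geq1$. By symmetry we may assume that the midpoint of $c'$ lies on the copy $\gamma_1'$ of $AB$ that was parallel to $\gamma_1$. The ends of $c'$ lie on the sides $BC$ and $AD$ of the two triangles next to $\gamma_1'$.

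The triangle $ABD$ was not touched by the bypass along $c$. The new triangle $ABC$ contains the old strip between $\gamma_1'$ and $\gamma_1$, and its side $BC$ contains the half of $\gamma_1$ at $B$. So we can slide this half of $c'$ to a short arc across the strip, near $B$. Then $c'$ is disjoint from $c$, and the bypass along $c'$ can be attached first. But at that stage a half of $c'$ lies in a strip, so the attachment creates a boundary parallel arc. This contradicts Lemma~\ref{states}.
\end{proof}

The vertices of weight $2b-1$ in such a sequence form a path $s_-=s_0,\ldots,s_{k+1}=s_+$, with one edge for each transfer. For a positively ordered triangle $(s,s',e)$, say that $s'$ is one positive step from $e$ around $s$. After the transfer from $s_{i-1}$ to $s_i$, the vertex of weight $1$ is one positive step from $s_{i-1}$ around $s_i$. Rotations move it by further positive steps, and $s_{i+1}$ is one more positive step away. Measuring turns in this direction, we conclude that
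\begin{equation}\label{turn}
c_i\geq2\quad\text{for all } i.
\end{equation}
Conversely, every path satisfying \eqref{turn} comes from some sequence of transfers and rotations.

\begin{lemma}\label{slope}
There are constants $\kappa$ and $\kappa_0$, depending only on $b$, with the following property. If a contact structure on a two-bridge knot exterior consists of two end pieces joined by $k+1$ transfers and some rotations, then its boundary has slope $\sigma+\kappa(k+1)+\kappa_0$.
\end{lemma}

\begin{proof}
Let $t$ be the slope and $F$ the surface of the path. The algebraic intersection number of $\partial F$ with the Legendrian divides is $2b(t-\sigma)$. On each component of $\partial\Sigma\times[0,1]$ the divides are $2b$ vertical lines, through the endpoints of the dividing arcs of $\Sigma$. So the intersection number is the total displacement of the four points of $\partial F$ along $\partial\Sigma$, plus a contribution from the end pieces.

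At a level with dividing set $(2b-1)s+e$, let $F$ follow one dividing arc in each of the two parallel families. Moving $F$ to a parallel arc displaces its two ends in opposite directions along $\partial\Sigma$, so the choice of arcs does not affect the total. It follows that a rotation contributes $0$. It also follows that the contribution of the end pieces is determined by their four collars, and so depends only on $b$.

For a transfer, let $F$ follow the middle arcs of the families, both before and after. The ends of these arcs are diametrically opposite the ends of $e$. So the contribution is the total displacement of the four ends of $e$, plus a term that depends only on $b$ and the smooth model of the saddle. Each of the $2b-1$ pivots shifts two ends of $e$ by one place, in a direction fixed by the orientation of $\Sigma$. Hence all transfers contribute the same amount.
\end{proof}

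%------------------------------------------------------------------------
\subsection{The non-thickenable slopes}
%------------------------------------------------------------------------
\begin{proof}[Proof of Theorem~\ref{twobridge}]
The proof has four steps. The first two restrict the knot and the slope, and the last two construct the tori.

\smallskip
\noindent{\bf Step 1:} If $S$ is rigid and has non-integral slope, then its path is the Seifert path.

Let $b_0\geq2$ be the denominator of the slope. Orient the meridian disks of $S$ using $K$, and let $\rho$ be their common value of $\eu$. By (S1) and (S2) we have $\rho\equiv\pm1\pmod{b_0}$, so $\rho\neq0$.

Take a level with dividing set $(2b-1)s_i+e$ and cap it off to a sphere. The curve separating the two arcs of $s_i$ meets the dividing set twice. So it bounds a disk in the sphere with one dividing arc, and this disk has $\eu=0$. The disk is the union of a pair of pants and two meridian disks, and $\eu$ is additive. The pair of pants has $b$ regions of each sign, all disks, so it has $\eu=0$. Thus the two meridian disks, oriented as parts of the sphere, have opposite values of $\eu$. Since $\rho\neq0$, the knot passes through them in opposite directions. So every $s_i$ is orientable, and by \eqref{turn} the path is the Seifert path.

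\smallskip
\noindent{\bf Step 2:} Identifying the knots and the slopes.

Fix $b\geq2$. For odd $n\geq3$ with $n-2$ prime to $b$, the positive $(2,n)$-torus knot has a non-thickenable torus with two dividing curves of slope $(n-2)/b$ \cite{ELT12}. This torus is rigid. By Step~1 its path is the Seifert path, which has $n$ edges and whose bands are positive Hopf bands. So positive turns, in the sense of \eqref{turn}, correspond to positively twisted bands. Taking $n=3$ and $n=2b+3$ also gives $\kappa=1/b$ and $\kappa_0=-2/b$. The slope in Lemma~\ref{slope} is therefore
\begin{equation}\label{formula}
\sigma+\frac{k-1}{b}.
\end{equation}

Now let $S$ be any non-thickenable torus of non-integral slope for $K$. After attaching bypasses along ruling curves, which cannot change the slope, we may assume that $S$ is rigid. By Step~1 and \eqref{turn}, all the bands given by the Seifert path are positively twisted. So $K$ is positive, and by \eqref{formula} the slope is $(2g-1)/b$. This proves Item~(1) and one direction of Item~(2).

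\smallskip
\noindent{\bf Step 3:} Constructing the solid tori.

Let $K$ be positive, and suppose $t=(2g-1)/b$ is not an integer. The Seifert path satisfies \eqref{turn}. So we can build a contact structure on $E$ by joining two end pieces with transfers and with bypasses of type (2) that follow this path. Its boundary has slope $t$ by \eqref{formula}.

We fill in $E$ in two ways. Let $\Delta^+$ be a convex disk with $b$ boundary parallel dividing arcs, each cutting off a negative half-disk, so that its positive region is connected. Let $\Delta^-$ have the opposite signs. These dividing sets are invariant under rotation by $2\pi/b$. So we can glue the ends of the invariant contact structure on $\Delta^\pm\times[0,1]$ to get a solid torus $S^\pm$ that matches $\partial E$. We claim that both contact structures $E\cup S^\pm$ on $S^3$ are tight.

An end piece, together with the parts of $S^\pm$ next to it, consists of two tight balls joined by a contact $1$-handle. So it is a tight ball. It is now enough to show that every level, when capped off, has connected dividing set. For then every bypass is trivial on the sphere, and $S^3$ is the union of two tight balls.

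Orient the capped sphere as $\Sigma$. The two caps through which $K$ passes in one direction have connected positive region, and we call their holes positive. The other two caps have connected negative region, and we call their holes negative. In our sequence only orientable vertices have weight greater than $1$. So every strip touches a positive hole and a negative hole, and so does every triangle or quadrilateral.

Moreover, some positive region touches both positive holes. If there are two quadrilaterals, one of them is positive and it touches all four holes. Otherwise we are in the middle of a transfer. Then a single arc joins the two positive holes, and one of the triangles next to it is positive. It follows that the positive region of the sphere is connected. The same argument applies to the negative region, so the dividing set is connected.

Thus $S^+$ and $S^-$ are solid tori in $(S^3,\xi_{std})$ of slope $t$, with the same exterior $E$.

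\smallskip
\noindent{\bf Step 4:} The tori $S^\pm$ are non-thickenable.

The meridian disks of $S^\pm$ have $\eu=\mp(b-1)$. By (S1) and (S2) this extreme value forces the meridian disks of $S_0^\pm$ to have $\eu=\mp(b_0-1)$, where $b_0\geq2$ is the denominator of $t$. So the basic slices of $S_0^+$ and $S_0^-$ have opposite signs.

Suppose one of $S^\pm$ lies in a solid torus of a different slope. Then $\partial E$ has a collar $Q\subset E$ that ends in a basic slice, whose outer slope we may take in $(t,\lceil t\rceil)$. Both $S^+\cup Q$ and $S^-\cup Q$ are solid tori for $K$ in $(S^3,\xi_{std})$ with two dividing curves. So both are universally tight. By (S2), the sign of the last basic slice of $Q$ agrees with the signs in $S_0^+$ and also with the signs in $S_0^-$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{eight}]
Attach bypasses along ruling curves until $b=1$ or $S$ is rigid. If $S$ started with two dividing curves it still has two, so in the rigid case its slope is not an integer. Steps~1 and~2 above then show that $K$ is positive. So if $K$ is not positive we reach $b=1$, and then $S$ is a standard neighborhood of a Legendrian knot.

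For the figure eight knot we allow any number of dividing curves. A path satisfying \eqref{turn} corresponds to one of the continued fractions $5/2=3-1/2$ and $5/3=2-1/3$, so $k=2$. By \eqref{formula} a rigid solid torus would have the non-integral slope $\sigma+1/b$. This is impossible because the knot is not positive. So again we reach a standard neighborhood of a Legendrian knot. Every Legendrian figure eight knot destabilizes to one with maximal $\tb$ \cite{EH01}, so this neighborhood lies in a standard neighborhood of such a knot.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BP00}
Y.~Bae and C.-Y. Park. An upper bound of arc index of links. {\em Math. Proc. Cambridge Philos. Soc.}, 129, 2000.

\bibitem{Barannikov94}
S.~A. Barannikov. The framed Morse complex and its invariants. {\em Adv. Soviet Math.}, 21, 1994.

\bibitem{CEM24}
A.~Chakraborty, J.~B. Etnyre, and H.~Min. Cabling Legendrian and transverse knots. {\em J. Differential Geom.}, 126, 2024.

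\bibitem{CEMR25}
R.~Chatterjee, J.~B. Etnyre, H.~Min, and T.~Rodewald. Cable links of uniformly thick knot types. arXiv:2507.03185.

\bibitem{CP05}
Yu.~V. Chekanov and P.~E. Pushkar'. Combinatorics of fronts of Legendrian links and the Arnol'd 4-conjectures. {\em Russian Math. Surveys}, 60, 2005.

\bibitem{DP13}
I.~A. Dynnikov and M.~V. Prasolov. Bypasses for rectangular diagrams. A proof of the Jones conjecture and related questions. {\em Trans. Moscow Math. Soc.}, 2013.

\bibitem{EH01}
J.~B. Etnyre and K.~Honda. Knots and contact geometry I: Torus knots and the figure eight knot. {\em J. Symplectic Geom.}, 1, 2001.

\bibitem{EH05}
J.~B. Etnyre and K.~Honda. Cabling and transverse simplicity. {\em Ann. of Math. (2)}, 162, 2005.

\bibitem{ELT12}
J.~B. Etnyre, D.~J. LaFountain, and B.~Tosun. Legendrian and transverse cables of positive torus knots. {\em Geom. Topol.}, 16, 2012.

\bibitem{ELT25}
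J.~B. Etnyre, Y.~Li, and B.~Tosun. Knotted solid tori in contact manifolds. arXiv:2502.15165.

\bibitem{ENV13}
J.~B. Etnyre, L.~Ng, and V.~V\'ertesi. Legendrian and transverse twist knots. {\em J. Eur. Math. Soc.}, 15, 2013.

\bibitem{EV18}
J.~B. Etnyre and V.~V\'ertesi. Legendrian satellites. {\em Int. Math. Res. Not.}, 2018.

\bibitem{GM20}
W.~George and M.~Myers. Positive twist knots and the uniform thickness property. {\em J. Knot Theory Ramifications}, 29, 2020.

\bibitem{Giroux00}
E.~Giroux. Structures de contact en dimension trois et bifurcations des feuilletages de surfaces. {\em Invent. Math.}, 141, 2000.

\bibitem{HT85}
A.~Hatcher and W.~Thurston. Incompressible surfaces in 2-bridge knot complements. {\em Invent. Math.}, 79, 1985.

\bibitem{Honda00a}
K.~Honda. On the classification of tight contact structures I. {\em Geom. Topol.}, 4, 2000.

\bibitem{Honda02}
K.~Honda. Gluing tight contact structures. {\em Duke Math. J.}, 115, 2002.

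\bibitem{JP17}
A.~Jim\'enez Pascual. On adequacy and the crossing number of satellite knots. Preprint, 2017.

\bibitem{KL23}
E.~Kalfagianni and C.~R.~S. Lee. Jones diameter and crossing number of knots. {\em Adv. Math.}, 417, 2023.

\bibitem{KM24}
E.~Kalfagianni and R.~McConkey. Crossing numbers of cable knots. {\em Bull. Lond. Math. Soc.}, 56, 2024.

\bibitem{Kalman08}
T.~K\'alm\'an. Maximal Thurston-Bennequin number of $+$adequate links. {\em Proc. Amer. Math. Soc.}, 136, 2008.

\bibitem{Kirby97}
R.~Kirby. Problems in low-dimensional topology. In {\em Geometric topology (Athens, GA, 1993)}. Amer. Math. Soc., 1997.

\bibitem{Lackenby14}
M.~Lackenby. The crossing number of satellite knots. {\em Algebr. Geom. Topol.}, 14, 2014.

\bibitem{LT16}
H.~J. Lee and H.~Takioka. On the arc index of cable links and Whitehead doubles. {\em J. Knot Theory Ramifications}, 25, 2016.

\bibitem{LR20}
C.~Leverson and D.~Rutherford. Satellite ruling polynomials, DGA representations, and the colored HOMFLY-PT polynomial. {\em Quantum Topol.}, 11, 2020.

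\bibitem{MB98}
H.~R. Morton and E.~Beltrami. Arc index and the Kauffman polynomial. {\em Math. Proc. Cambridge Philos. Soc.}, 123, 1998.

\bibitem{Nakamura00}
T.~Nakamura. Positive alternating links are positively alternating. {\em J. Knot Theory Ramifications}, 9, 2000.

\bibitem{NR13}
L.~Ng and D.~Rutherford. Satellites of Legendrian knots and representations of the Chekanov-Eliashberg algebra. {\em Algebr. Geom. Topol.}, 13, 2013.

\bibitem{Rutherford06}
D.~Rutherford. The Thurston-Bennequin number, Kauffman polynomial, and ruling invariants of a Legendrian link: the Fuchs conjecture and beyond. {\em Int. Math. Res. Not.}, 2006.

\bibitem{Schubert54}
H.~Schubert. \"Uber eine numerische Knoteninvariante. {\em Math. Z.}, 61, 1954.

\bibitem{Schultens03}
J.~Schultens. Additivity of bridge numbers of knots. {\em Math. Proc. Cambridge Philos. Soc.}, 135, 2003.

\bibitem{STZ17}
V.~Shende, D.~Treumann, and E.~Zaslow. Legendrian knots and constructible sheaves. {\em Invent. Math.}, 207, 2017.

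\bibitem{TT25}
S.~A. Taylor and M.~Tomova. The bridge number of satellite knots, links, and spatial graphs in the 3-sphere and lens spaces. Preprint, 2025.

\end{thebibliography}
\end{document}
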